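\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\w}{\mathsf w}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Compactly Supported Stationary Euler Flows\\ of Arbitrary Shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every bounded connected open subset of the plane carries a
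$C^\infty$ stationary solution of the incompressible Euler equations that
vanishes identically outside it. Inside the set, the velocity has only zeros
of finite order, and closed streamlines exhaust the set. No symmetry, boundary
regularity or bound on the number of holes is assumed. We also construct
stationary vortex patches with compactly supported velocity, made of an outer
patch of unit vorticity and finitely many inner components, whose outer patch
is arbitrarily close to any prescribed smooth domain.

The solutions are not obtained by bifurcation from a radial flow. We place
concentrated vortices in a background whose vorticity is a large multiple of
the stream function, so that only neighbours interact, and we balance the
forces by means of a rigid prestressed framework.
\end{abstract}

\maketitle

\section{Introduction}

The velocity $u$ and the pressure $p$ of an ideal fluid filling the plane obey
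the Euler equations
\[
 \partial_tu+(u\cdot\nabla)u=-\nabla p,\qquad \dv u=0 .
\]
Write $u=\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi)$. The vorticity
$\omega=\Delta\psi$ is transported by $u$, so the flow is stationary exactly
when
\begin{equation}\label{steady}
 \nabla^\perp\psi\cdot\nabla\Delta\psi=0\qquad\text{in }\R^2 .
\end{equation}
For a piecewise constant vorticity, \eqref{steady} means that $\psi$ is
constant on every interface. This paper concerns solutions whose
\emph{velocity} has compact support, and asks which shapes the support can
have.

\subsection{Stationary flows with compact support}

Every radial function solves \eqref{steady}, and so does a sum of radial
functions with different centres and disjoint supports. Such flows are called
locally radial, and several theorems say that there are no others under
additional hypotheses. Hamel and Nadirashvili \cite{HN} and Ruiz \cite{Ruiz}
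proved radial symmetry for flows without stagnation points in annular regions.
G\'omez-Serrano, Park, Shi and Yao \cite{GPSY} proved it for compactly
supported vorticities of one sign.

Compactly supported flows that are not locally radial were found only
recently. G\'omez-Serrano, Park and Shi \cite{GPS} obtained sign-changing
patches with three layers by a Nash--Moser scheme. Enciso, Fern\'andez, Ruiz
and Sicbaldi \cite{EFRS} obtained continuous velocities from a Schiffer-type
problem. Enciso, Fern\'andez and Ruiz \cite{EFR} reached the class $C^k$ for
every finite $k$. All three constructions bifurcate from radial flows. Their
supports are close to a disc or an annulus and have a discrete rotational
symmetry.

\subsection{Concentrated vortices and desingularization}

A second source of equilibria is the replacement of point vortices by small
cores; see \cite{Tur,SV,HM,HW}. Baroncini, Cantero, Garc\'ia, Hassainia and
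Mateu \cite{BCGHM} placed such cores \emph{inside} a patch, and obtained
rotating configurations made of an outer patch and a polygon of concentrated
inner components. Xue and Zhan \cite{XZ} then obtained rotating patches with
any number of zero-vorticity holes. In both works the outer boundary is a small
perturbation of a circle. Crowdy's explicit multipolar vortices \cite{Cro} have
noncircular outer boundaries and compactly supported velocity, but they contain
point vortices and belong to special symmetric families.

The starting point of the present paper is the configuration of \cite{BCGHM}.
We use concentrated inner components as controls, and show that they can hold
the outer boundary in any shape.

\subsection{Main results}

A \emph{domain} is a nonempty, bounded, connected open subset of $\R^2$.

\begin{theo}\label{main}
For every domain $D$ there is a solution $\psi\in C^\infty(\R^2)$ of
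\eqref{steady} with the following properties, where $u=\nabla^\perp\psi$.
\begin{enumerate}
\item $\psi$ and all its derivatives vanish on $\R^2\setminus D$.
\item $\Delta u=Vu$ in $D$ for some $V\in C^\infty(D)$, and $u$ vanishes to
infinite order at no point of $D$. In particular $u\ne0$ almost everywhere in
$D$, and $\operatorname{supp}u=\overline D$.
\item Every compact subset of $D$ lies in a domain $\Sigma\Subset D$ bounded by
finitely many closed streamlines on which $u\neq0$.
\end{enumerate}
\end{theo}

Thus $D$ is exactly the set of points at which $u$ is not flat. The second
result is the counterpart for vortex patches.

\begin{theo}\label{patch}
Let $D$ be a domain with smooth boundary, let $m\in\mathbb N$ and let
$\epsilon>0$. There are a domain $D'$, whose boundary is analytic and is a
normal graph over $\partial D$ of $C^m$ norm less than $\epsilon$, and a
stationary solution with the following properties.
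\begin{enumerate}
\item The vorticity takes finitely many values. Its interfaces are $\partial
D'$ and finitely many disjoint Jordan curves in $D'$, of class $C^{1,\nu}$ for
all $\nu<1$.
\item $\omega=1$ and $u\ne0$ at all points of $D'$ close to $\partial D'$.
\item $\omega=0$ and $u=0$ outside $\overline{D'}$, in particular in the holes
of $D'$.
\end{enumerate}
\end{theo}

\begin{rem}[The flows are nowhere radial]
The closure of any domain is the support of a flow made of infinitely many
disjoint radial vortices. Properties (2) and (3) exclude such examples. Indeed,
suppose that $v=(x-x_0)^\perp\cdot\nabla\psi$ vanishes on an open subset of
$D$. Since $\Delta v=Vv$, it vanishes everywhere, and $D$ is invariant under
the rotations about $x_0$. For any other $D$, the flow of Theorem \ref{main} is
radial on no open subset of $D$. To the best of our knowledge, these are the
first compactly supported $C^\infty$ stationary flows that are not locally
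radial, and the first whose support can be prescribed.
\end{rem}

\begin{rem}[Relation with the rigidity theorems]
Our flows have interior stagnation points and their vorticity changes sign, as
\cite{HN,Ruiz,GPSY} lead one to expect. In Theorem \ref{patch} we control
neither the number nor the size of the inner vorticity levels.
\end{rem}

\begin{rem}[Rotating configurations]
Let $\omega$ be given by Theorem \ref{patch}, let $\overline{D'}\subset B(0,R)$
and let $\Omega,\lambda\in\R$. Then $2\Omega\mathbf 1_{B(0,R)}+\lambda\omega$
rotates uniformly with angular velocity $\Omega$, because its relative stream
function equals $\lambda\psi$ plus a constant in $B(0,R)$. This type of
superposition goes back to \cite{CF}. It gives rotating configurations with a
circular outer patch and an inner interface close to any prescribed curve.
\end{rem}

\subsection{Outline of the proof}

We solve
\[
 -\Delta\psi+g(x,\psi)=\sum_i q_i\rho_i ,
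\]
where $g$ is nondecreasing in $\psi$ and the $\rho_i$ are concentrated
densities. Near the edge of the support, $g$ behaves like $\psi\log^4(1/\psi)$.
This makes $\psi$ compactly supported (compare \cite{Vaz}) and also smooth, so
that no free boundary has to be tracked. The solution is stationary if each
core has the right profile and feels no force.

The main step glues several such flows with disjoint supports into one. We
surround them by a very weak layer in which $g=k^2\psi$ with $k$ large. There
$\psi$ decays exponentially away from each flow, and has a saddle in every
narrow gap. A small vortex placed at such a saddle acts as a bar between two
flows, and its circulation sets the tension of the bar. If the bars form a
rigid framework, all forces can be balanced. A self-stress of the framework
keeps the circulations away from zero.

Gluing radial vortices along a triangular lattice approximates any shape.
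Gluing further and further layers, of rapidly decreasing amplitude, reaches the
shape exactly.

Balanced networks of exponentially interacting bumps were used for semilinear
equations by Musso, Pacard and Wei \cite{MPW} and by Ao, Musso, Pacard and Wei
\cite{AMPW}, whose solutions decay but are not compactly supported. Different
vorticity functions in different regions are also used in \cite{EFR}. The
treatment of a single core is the usual Lyapunov--Schmidt reduction.

\subsection{Organization of the paper}

Section \ref{sec:form} reduces \eqref{steady} to a fixed-point problem. Section
\ref{sec:base} describes the base configuration and the frameworks, and states
the gluing result, which is proved in Section \ref{sec:glue}. Section
\ref{sec:proof} contains the proofs of the two theorems. Appendix \ref{app}
gathers the auxiliary elliptic results.

\section{Formulation of the problem}\label{sec:form}

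\subsection{Notation and vorticity laws}

We fix an open disc $\cB$ containing the $2$-neighbourhood of $D$, and write
$B_r=B(0,r)$. For a domain $\cD$ we set
\[
 \cD^{+\eta}=\{x:\dist(x,\cD)<\eta\},\qquad
 \cD^{-\eta}=\{x\in\cD:\dist(x,\partial\cD)>\eta\}.
\]
Let $N=-\frac1{2\pi}\log|x|$, and let $G_k=\frac1{2\pi}K_0(k|x|)$ be the
fundamental solution of $-\Delta+k^2$. Recall that $G_k>0$, that $\int
G_k=k^{-2}$, that $G_k-N$ is locally Lipschitz, and that $k^{-1}\log
G_k\to-|x|$ locally uniformly in $\R^2\setminus\{0\}$ as $k\to\infty$.

The \emph{wrench} of a force $F$ applied at $y$ is $\w(y,F)=(F,y^\perp\cdot
F)\in\R^3$. A bounded, compactly supported field $X$ that is locally a gradient
is the gradient of a compactly supported function. Hence
\begin{equation}\label{zerow}
 \int\w(x,X(x))\,dx=0 .
\end{equation}
We also use the symmetric stress tensor
\[
 \mathsf S_k(v,v')=\tfrac12(\nabla v\otimes\nabla v'+\nabla v'\otimes\nabla v)
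 -\tfrac12(\nabla v\cdot\nabla v'+k^2vv')\,\mathrm{Id},
\]
which satisfies
\begin{equation}\label{stress}
 2\dv\mathsf S_k(v,v')=(\Delta v-k^2v)\nabla v'+(\Delta v'-k^2v')\nabla v .
\end{equation}
Its \emph{flux} out of a set $O$ is $\int_{\partial O}\w(x,\mathsf
S_kn)=\int_O\w(x,\dv\mathsf S_k)$. Taking $k=0$ gives
\begin{equation}\label{cons}
 \int\w(x,\Delta\psi\,\nabla\psi)\,dx=0
 \qquad\text{for compactly supported }\psi\in H^2 .
\end{equation}

Fix a nondecreasing function $T\in C(\R)\cap C^\infty(0,\infty)$ such that
$T=0$ on $(-\infty,0]$, $T(s)=s\log^4(1/s)$ for small $s>0$, and $T(s)=s$ for
$s\ge1$. A \emph{tail law} is a function
\[
 \tau_{k,b}(s)=k^2b\,T(s/b),\qquad k,b>0 .
\]
It equals $k^2s$ for $s\ge b$, and
\begin{equation}\label{tail}
 \tau_{k,b}(s)\ge k^2(s-b)\quad(s\in\R),\qquad
 \tau_{k,b}(s)\le k^2(s+b)\quad(s\ge-b).
\end{equation}

A \emph{law with body $U$}, where $U\subset\cB$ is compact, is a function
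$g(x,s)$ of the following kind. For $x\notin U$ it is a tail law
$\tau_{k,b}(s)$. The body is divided into finitely many regions, and on each of
them $g$ is a smooth, Lipschitz, nondecreasing function of $s$ alone that
vanishes at $s=0$. For bounded $\varrho$, convex minimization gives a unique
solution of
\begin{equation}\label{mono}
 -\Delta\psi+g(x,\psi)=\varrho\ \text{ in }\cB,\qquad\psi=0\ \text{ on }\partial\cB,
\end{equation}
and $\psi\in W^{2,r}(\cB)$ for all $r<\infty$. The comparison principle holds,
and it gives
\begin{equation}\label{contr}
 \|\psi-\psi'\|_\infty\le C_{\cB}\|\varrho-\varrho'\|_\infty .
\end{equation}
By compactness and uniqueness, $\varrho\mapsto\psi$ is continuous from bounded
sets of $L^\infty$, with the weak-$*$ topology, to $C^1(\overline\cB)$.

\subsection{Vortex cores}

The following lemma is proved in Appendix \ref{app}.

\begin{lem}\label{core}
There are $\delta_0>0$, a bounded function $f\in C^\infty(\R)$ with $f\ge0$ and
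$f=0$ on $(-\infty,0]$, and a bounded continuous map
\[
 \{h\in C(\overline B_3):\|h\|_\infty\le\delta_0\}\ni h\longmapsto
 (\Phi,\lambda_0,\lambda)\in C(\overline B_3)\times\R\times\R^2
\]
with the following properties. One has $\Phi<0$ for $|z|\ge2$ and $M:=\int
f(\Phi)\in[\frac12,2]$, and the density $\rho[h]:=f(\Phi)/M$ satisfies
\[
 \int z\,\rho[h]\,dz=0,\qquad
 \Phi/M=N*\rho[h]+h+\lambda_0+\lambda\cdot z\quad\text{in }\overline B_3 .
\]
\end{lem}

Let $\mathcal R$ be the set of densities $\rho$ supported in $\overline B_2$
with $0\le\rho\le2\sup f$ and $\int\rho=1$. It is convex and weak-$*$ compact.
A \emph{core} has a centre $y$, a radius $\eps$, a charge $q\neq0$ and a
profile $\rho\in\mathcal R$. It contributes $q\rho^{y,\eps}$ to the right-hand
side of \eqref{mono}, where $\rho^{y,\eps}(x)=\eps^{-2}\rho((x-y)/\eps)$. Given
$\psi\in C^1$, the \emph{force} on the core and its \emph{ambient field} are
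\[
 F=q\int\rho^{y,\eps}\nabla\psi\,dx,\qquad
 h=\tilde h-\tilde h(0),\quad\text{where }
 \tilde h(z)=q^{-1}\psi(y+\eps z)-N*\rho(z).
\]
The core is \emph{adapted} to $\psi$ if $\rho=\rho[h]$. In that case
\begin{equation}\label{adapt}
 \Phi(z)/M=q^{-1}\psi(y+\eps z)+\text{const}+\lambda\cdot z .
\end{equation}
Applying \eqref{zerow} to $f(\Phi)\nabla\Phi$ and using $\int z\rho=0$, we find
\begin{equation}\label{adaptw}
 \lambda=-\eps q^{-2}F,\qquad
 \int q\rho^{y,\eps}\,\w(x,\nabla\psi)\,dx=\w(y,F).
\end{equation}
In particular, an adapted core with $F=0$ is a smooth function of $\psi$ in
$B(y,3\eps)$.

\subsection{Reduction to a fixed-point problem}

\begin{defi}
A \emph{scheme} $\cS$ consists of the following data.
\begin{itemize}
\item A law $g$ with body $U$ and tail law $\tau_{k,b}$.
\item A cube $\mathcal P=[-1,1]^n$, $n\ge0$, and a finite set $I$ of cores.
Their radii $\eps_i$ are fixed, and their centres $y_i$ and charges $q_i\ne0$
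depend continuously on $p\in\mathcal P$. The discs $\overline B(y_i,3\eps_i)$
are disjoint, and each lies in the interior of one region of $U$.
\item A map $E:\cZ\times C^1(\overline\cB)\to\R^n$, where $\cZ=\mathcal
P\times\mathcal R^I$, which is continuous for the seminorm
$\|\psi\|_{1,U}=\sup_U(|\psi|+|\nabla\psi|)$.
\end{itemize}
For $\zeta=(p,(\rho_i))\in\cZ$, we denote by $\psi_\zeta$ the solution of
\eqref{mono} with $\varrho=\sum q_i\rho_i^{y_i,\eps_i}$.
\end{defi}

Let $\pi$ be the nearest-point projection onto $\mathcal P$. When the ambient
fields $h_i$ of $(\zeta,\psi)$ have norm at most $\delta_0$, we put
\[
 \mathcal M(\zeta,\psi)=\big(\pi(p-E(\zeta,\psi)),\,(\rho[h_i])_{i\in I}\big).
\]
If $\zeta=\mathcal M(\zeta,\psi)$, then all cores are adapted, and each
coordinate satisfies
\begin{equation}\label{face}
 E_\alpha=0,\quad\text{or}\quad p_\alpha=1\text{ and }E_\alpha<0,
 \quad\text{or}\quad p_\alpha=-1\text{ and }E_\alpha>0 .
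\end{equation}

\begin{defi}
A scheme is \emph{admissible} if every $\psi_\zeta$ vanishes near $\partial\cB$
and the following conditions hold, the first three for all $\zeta\in\cZ$ and
$\psi=\psi_\zeta$.
\begin{enumerate}
\item[(A1)] $\psi>b$ on $\partial U$. If $x\in U$ lies in the closure of two
regions, the exterior of $U$ included, then their laws coincide near
$s=\psi(x)$.
\item[(A2)] $\|h_i\|_\infty<\delta_0$ for all $i$.
\item[(A3)] If $\zeta=\mathcal M(\zeta,\psi)$, then $p\in(-1,1)^n$.
\item[(A4)] There is $C$ such that $\max_i|F_i|\le C\,|\sum_i\w(y_i,F_i)|$ for
all $(\zeta,\psi)\in\cZ\times C^1(\overline\cB)$ with $E(\zeta,\psi)=0$.
\end{enumerate}
It \emph{realizes} a domain $\cD$ \emph{within} $\eta$ if $\cD^{-\eta}\subset
U$, and if $U$ and the supports of all the $\psi_\zeta$ lie in one compact
subset of $\cD^{+\eta}$.
\end{defi}

Since $\cZ$ is compact and $\zeta\mapsto\psi_\zeta$ is continuous, every
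admissible scheme has a \emph{margin} $\delta(\cS)>0$: conditions (A1)--(A3)
hold for every pair $(\zeta,\psi)$ with
$\|\psi-\psi_\zeta\|_{1,U}\le\delta(\cS)$. By (A1), near each point of $U$ the
function $g(x,\psi)$ is a smooth function of $\psi$ alone. In particular
$g(x,\psi)\nabla\psi$ is locally a gradient.

We call $\psi_\zeta$ a \emph{steady state} of $\cS$ if all cores are adapted to
it and all $F_i$ vanish. We denote by $\|\cS\|_m$ the supremum of
$\max_{|\alpha|\le m}\|\partial^\alpha\psi\|_\infty$ over the steady states.

\begin{pro}\label{exist}
An admissible scheme has a steady state. Every steady state, extended by zero,
is a $C^\infty$ solution of \eqref{steady}, and $\|\cS\|_m<\infty$ for all $m$.
\end{pro}

\begin{proof}
By the Schauder--Tychonoff theorem, the map $\zeta\mapsto\mathcal
M(\zeta,\psi_\zeta)$ has a fixed point. There $E=0$, by (A3). Insert the
equation for $\psi_\zeta$ into \eqref{cons}. The law contributes nothing by
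\eqref{zerow}, so \eqref{adaptw} gives $\sum\w(y_i,F_i)=0$. Then (A4) gives
$F_i=0$ for all $i$.

Let $\psi$ be any steady state. Near each point of $U$ it solves
$\Delta\psi=\mathcal G(\psi)$ with $\mathcal G$ smooth. By compactness, this
holds on balls of a fixed radius and with $\mathcal G$ in a bounded subset of
$C^\infty$. Elliptic estimates then bound all derivatives near $U$. Outside $U$
we have $\psi\ge0$ by the maximum principle, and Lemma \ref{flat} bounds all
derivatives. Since $\Delta\psi$ is locally a function of $\psi$ everywhere,
\eqref{steady} holds.
\end{proof}

Schemes can be rescaled. For $c>0$, replace $g$ by $c\,g(x,s/c)$, $q_i$ by
$cq_i$ and $E$ by $E(\zeta,\psi/c)$. This multiplies each $\psi_\zeta$ by $c$
and preserves admissibility.

\section{The base configuration and the choice of the geometry}\label{sec:base}

\subsection{A single vortex}

\begin{lem}\label{disc}
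Let $\overline B(c,t)$ be at distance at least $1$ from $\partial\cB$. For
every small $\eta>0$, the disc $B(c,t)$ is realized within $\eta$ by an
admissible scheme with no parameter $p$ and with a single core, centred at $c$.
\end{lem}

\begin{proof}
Take $U=\overline B(c,t)$, the law $k^2s$ in $U$, the charge $q=1$ and
$b=e^{-k(t+\eta/2)}$. Let $k$ be large and then $\eps$ small. Put
$P=G_k*\rho^{c,\eps}$. By \eqref{tail}, $P-b$ and $P+b$ are a subsolution and a
supersolution, so $|\psi_\zeta-P|\le b$. Hence $\psi_\zeta>b$ on $\partial U$,
and $0\le\psi_\zeta\le2b$ at distance at least $3\eta/4$ from $U$. By Lemma
\ref{dead} and the maximum principle, $\psi_\zeta=0$ at distance at least
$7\eta/8$. The function $\psi_\zeta-P$ solves $\Delta v=k^2v$ in $U$, and
$G_k-N$ is Lipschitz, so $\|h\|_\infty\le C(k)\eps$. Conditions (A3) and (A4)
are trivial.
\end{proof}

\subsection{Frameworks}

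Let $0<t\le\frac14$. Let $\cD_j$ be finitely many smooth domains, at distance
at least $2t$ from one another and at least $1$ from $\partial\cB$. Put
\[
 d_j=\dist(\cdot,\cD_j),\qquad d=\min_jd_j,\qquad U=\{d\le2t\},
\]
and assume that $d_j$ is smooth on $\{0<d_j<3t\}$. Some of the $\cD_j$ may be
discs $B(c_j,t)$, declared \emph{elementary}. For these we set $\mathcal
W_j=\{\w(c_j,F):F\in\R^2\}$, and for the others $\mathcal W_j=\R^3$.

A \emph{contact} $e$ is a point $\bar y_e$ at distance $t$ from two of the
domains, its \emph{ends} $j$ and $l$, and at larger distance from the others,
such that
\begin{equation}\label{nondeg}
 \Delta(d_j+d_l)(\bar y_e)>0 .
\end{equation}
The unit vectors $n_{e,j}=-\nabla d_j(\bar y_e)$ and $n_{e,l}=-\nabla d_l(\bar
y_e)$ are opposite. For a finite set $\mathcal C$ of distinct contacts, define
\[
 A:\R^{\mathcal C}\to\bigoplus_j\mathcal W_j,\qquad
 (As)_j=\sum_{e:\ j\text{ is an end of }e}s_e\,\w(\bar y_e,n_{e,j}).
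\]

\begin{defi}
These data form a \emph{framework} if
\begin{enumerate}
\item[(F1)] the range of $A$ is $\{W\in\bigoplus\mathcal W_j:\sum_jW_j=0\}$;
\item[(F2)] there is $\sigma\in\ker A$ with $\sigma_e\neq0$ for every $e$.
\end{enumerate}
A domain $\cD_j$ is \emph{buried} if $d_j\ge3t$ outside $U$.
\end{defi}

\begin{pro}[Gluing]\label{glue}
For every framework there is $\eta>0$ with the following property. For each
$j$, let $\cS_j$ be an admissible scheme with body $U_j$ that realizes $\cD_j$
within $\eta_j\le\eta$, given by Lemma \ref{disc} if $\cD_j$ is elementary. Let
$0<\eta_*\le\eta$ satisfy $\eta_j\le\eta_*$ whenever $\cD_j$ is not buried.
Then, for all $m\in\mathbb N$ and $\epsilon>0$, there is an admissible scheme
$\cS$ with body $U$ such that:
\begin{enumerate}
\item every $\psi_\zeta$ vanishes at distance at least $5\eta_*$ from $U$;
\item $\zeta$ includes the variables $\zeta^j$ of each $\cS_j$, on $U_j$ the law
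and the cores are those of $\cS_j$, and
$\|\psi_\zeta-\psi^j_{\zeta^j}\|_{1,U_j}\le\epsilon$, where $\psi^j$ refers to
$\cS_j$;
\item $\|\cS\|_i\le\max_j\|\cS_j\|_i+\epsilon$ for $i\le m$.
\end{enumerate}
\end{pro}

Two features will matter. The tolerance $\eta$ depends only on the geometry,
and the precision in (1) is not limited by that of the buried schemes. The
proof is given in Section \ref{sec:glue}.

\subsection{Lattices and sleeves}

\begin{lem}\label{lattice}
Every smooth domain $\cD\subset D$ is realized within any $\eta>0$ by an
admissible scheme.
\end{lem}

\begin{proof}
Choose a nonempty compact connected set $K$ with $\cD^{-\eta}\subset
K\subset\cD$. Consider the triangular lattice of mesh $4t$, with $t$ small. The
\emph{wheel} at a vertex consists of its six spokes and the six edges of the
surrounding hexagon. Let $\Gamma$ be the union of the wheels at the vertices of
the closed triangles that meet $K$. Take the elementary discs of radius $t$
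centred at the vertices of $\Gamma$, and the midpoints of the edges of $\Gamma$
as contacts.

Identify $\mathcal W_j$ with $\R^2$. A vector orthogonal to the range of $A$ is
an assignment of velocities to the vertices that preserves all edge lengths to
first order. It is a rigid motion on each triangle. The triangles of $\Gamma$
are connected through common edges, so it is a single rigid motion. This proves
(F1). Each wheel carries the element of $\ker A$ equal to $1$ on the spokes and
$-1$ on the hexagon. A generic linear combination of these gives (F2).

Apply Lemma \ref{disc} and Proposition \ref{glue} with $\eta_*\le t$. The body
is the union of the closed discs of radius $3t$ about the vertices. It contains
$K$ because $4t/\sqrt3<3t$, and all supports lie within $20t$ of $K$.
\end{proof}

\begin{lem}\label{sleeve}
Let $D_1\Subset D_2\subset D$ be smooth domains, and assume that no boundary
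curve of $D_1$ is a circle. There is a framework without elementary discs in
which $U=\overline{D_2}$, one of the domains is $D_1$, and $D_1$ is buried.
\end{lem}

\begin{proof}
Let $C_1,\dots,C_J$ be the components of $D_2\setminus\overline{D_1}$. Since
$D_2$ is connected, each $C_j$ is adjacent to a boundary curve $\Gamma_j$ of
$D_1$. Let $n$ be the outer normal of $D_1$. The vectors $\w(x,n(x))$,
$x\in\Gamma_j$, span $\R^3$. Otherwise a nonzero infinitesimal rigid motion
would be tangent to $\Gamma_j$, which would then be a circle. Their mean over
$\Gamma_j$ is zero, so $0$ is interior to their convex hull, and hence to the
convex hull of finitely many of them. Thus there are finitely many points
$x_e\in\Gamma_j$ whose vectors span $\R^3$ and satisfy
$\sum\sigma_e\w(x_e,n(x_e))=0$ with all $\sigma_e>0$.

Choose a smooth function $\gamma:\partial D_1\to[2,3]$ that equals $2$ exactly
at the points $x_e$, with $\gamma''>0$ there. For small $t$, let $\cD_j\subset
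C_j$ be obtained by moving the boundary of $C_j$ inwards along the normal, by
$t\gamma$ on $\partial D_1$ and by $2t$ on $\partial D_2$. Put $\cD_0=D_1$ and
$\bar y_e=x_e+tn(x_e)$.

The curves $\partial\cD_j$ and $\{d_0=2t\}$ touch at $x_e+2tn(x_e)$ with
different curvatures. So do their parallel curves $\{d_j=t\}$ and $\{d_0=t\}$
at $\bar y_e$. These bound disjoint sets, which gives \eqref{nondeg}.
Conditions (F1) and (F2) follow from the choice of the $x_e$. The gaps between
$\cD_0$ and the $\cD_j$ have width at most $3t$, so $U=\overline{D_2}$.
Finally, $\cD_0$ is buried when $t$ is small.
\end{proof}

\section{Gluing of admissible schemes}\label{sec:glue}

This section proves Proposition \ref{glue}.

\subsection{The law and the new cores}

Choose $c_0\in(0,t]$ such that distinct contacts are at least $c_0$ apart, and
$d_j(\bar y_e)\ge t+c_0$ when $j$ is not an end of $e$. Put $\kappa=c_0/20$. We
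shall fix, in this order,
\[
 \beta\le\kappa/20,\qquad \eta\le\beta^2,\qquad k\ \text{large},\qquad
 \eps\le k^{-2},\qquad a\ \text{small}.
\]
The numbers $\beta$ and $\eta$, and the constants in $O(\cdot)$, depend only on
the framework. The symbol $o(1)$ refers to $k\to\infty$. It is uniform in
$\zeta$, provided that $\eps$ and then $a$ are small enough.

Let $g_j$ be the law of $\cS_j$ and $\tau_j$ its tail law. Let $\chi$ be smooth
and nondecreasing, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$.
Set
\[
 \tilde\tau_j(s)=k^2s+\chi(s/a)\big(\tau_j(s)-k^2s\big).
\]
For small $a$, the function $\tau_j(s)-k^2s$ is positive and increasing on
$[a,2a]$, so $\tilde\tau_j$ is nondecreasing. With $\cO_j=\{d_j\le t/4\}$ and
$\hat b=e^{-k(2t+2\eta_*)}$, define
\[
 g(x,s)=\begin{cases}
 g_j(x,s),&x\in U_j,\\
 \tilde\tau_j(s),&x\in\cO_j\setminus U_j,\\
 k^2s,&x\in U\setminus\bigcup_j\cO_j,\\
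 \tau_{k,a\hat b}(s),&x\notin U.
 \end{cases}
\]
We keep the parameters and the cores of all the $\cS_j$. For each contact $e$
we order its ends as $(j,l)$ and write $n_e=n_{e,j}$. We add three parameters
$p_e^1,p_e^2,p_e^3\in[-1,1]$, and a core of radius $\eps$ with
\[
 y_e=\bar y_e+\beta\,(p_e^1n_e+p_e^2n_e^\perp),\qquad
 q_e=a\hat q_e,\qquad
 \hat q_e=\sgn(\sigma_e)\,e^{-k(t-\kappa-\kappa p_e^3/2)} .
\]
The map $E$ is defined in Section \ref{sec:balance}. We write
\[
 \phi=\psi_\zeta/a,\qquad P_e=\hat q_e\,G_k*\rho_e^{y_e,\eps},\qquad
 P=\sum_eP_e .
\]
For large $k$,
\begin{equation}\label{Pe}
 |P_e(x)|\le e^{-k(t+|x-\bar y_e|-2\kappa)}\qquad\text{if }|x-\bar y_e|\ge\kappa .
\end{equation}

\subsection{A priori bounds}

The functions $\psi^j=\psi^j_{\zeta^j}$ have disjoint supports, contained in
the $\cO_j$, and they are nonnegative outside $U_j$. Their sum solves the new
equation up to an error that tends to zero in $L^\infty$ as $a\to0$. By
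\eqref{contr}, $W^{2,r}$ estimates and interpolation,
\begin{equation}\label{close}
 \Big\|\psi_\zeta-\sum_j\psi^j\Big\|_{C^1(\overline\cB)}\longrightarrow0
 \qquad(a\to0),
\end{equation}
uniformly in $\zeta$. This proves (2). By the margins $\delta(\cS_j)$, it also
gives (A1) on $U_j$, (A2) for the old cores, and (A3) for the old parameters.
Moreover, for small $a$,
\begin{equation}\label{bc}
 \phi\ge1\ \text{ on }\partial U_j,\qquad
 \phi\le2\ \text{ on }\partial\cD_j^{+\eta_j}.
\end{equation}
The first bound follows from \eqref{close} and (A1) for $\cS_j$. For the
second, $\psi^j$ vanishes in a fixed neighbourhood of
$\partial\cD_j^{+\eta_j}$. In that neighbourhood $\psi_\zeta\to0$ uniformly,
and $\Delta\psi_\zeta=\tau_j(\psi_\zeta)$ wherever $\psi_\zeta>2a$. So Lemma
\ref{dead} applies with $c=2a$.

Consider the positive functions
\[
 \underline H_j=G_k*\mathbf 1_{\cD_j^{-\eta_j}},\qquad
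 \overline H_j=k^3\,G_k*\mathbf 1_{\cD_j^{+\eta_j}} .
\]
They satisfy $\underline H_j\le k^{-2}$ and $\overline H_j\le k$. For large $k$
we have $\overline H_j\ge3$ on $\partial\cD_j^{+\eta_j}$, since $k^{-1}\overline
H_j\to\frac12$ there. Uniformly on $\overline\cB$,
\begin{equation}\label{ld}
 \underline H_j\ge e^{-k(d_j+\eta_j+o(1))},\qquad
 \overline H_j\le e^{-k(d_j-\eta_j-o(1))} .
\end{equation}
The points $\bar y_e\pm tn_e$ belong to $\bigcup\overline{\cD_j}$. Hence, if
$|x-\bar y_e|\ge t/2$,
\[
 d(x)\le(t^2+|x-\bar y_e|^2)^{1/2}\le t+|x-\bar y_e|-t/3 .
\]
Together with \eqref{Pe} and \eqref{ld}, this gives
\begin{equation}\label{dom}
 |P|\le e^{-k(d+t/5)}\le\tfrac12\sum_j\underline H_j
 \qquad\text{where }d\le t/2\text{ or }d\ge3t/2 .
\end{equation}

\begin{lem}\label{barrier}
One has $\phi\ge\sum\underline H_j+P-\hat b$ in $\cB\setminus\bigcup U_j$, and
$\phi\le\sum\overline H_j+P+\hat b$ in $\cB\setminus\bigcup\cD_j^{+\eta_j}$.
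\end{lem}

\begin{proof}
Call the two barriers $\underline\phi$ and $\overline\phi$, and let $\hat
g(x,s)=g(x,as)/a$. The boundary inequalities follow from \eqref{bc}, \eqref{ld}
and \eqref{dom}. It remains to check that
\[
 \hat g(x,\underline\phi)\le k^2(\underline\phi+\hat b),\qquad
 \hat g(x,\overline\phi)\ge k^2(\overline\phi-\hat b).
\]
This is clear where the law is linear. Outside $U$ it follows from
\eqref{tail}, because $\underline\phi\ge-\hat b$ by \eqref{dom}. In
$\cO_j\setminus U_j$ we have $\underline\phi\le1$, so $\hat
g(x,\underline\phi)=k^2\underline\phi$. There also $\overline\phi=O(k)$, and
$\tilde\tau_j(as)\ge k^2as$ in this range of $s$ when $a$ is small.
\end{proof}

We draw three consequences, for large $k$.

First, $\phi>0$ on $\{d_j\le t/2\}\setminus U_j$, and $\phi<1$ on $\{t/4\le
d_j\le t/2\}$. This gives (A1) on $\partial\cO_j$.

Second, the domain nearest to a point of $\partial U$ is not buried. So
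\[
 \phi\ge\tfrac12e^{-k(2t+\eta_*+o(1))}-\hat b>\hat b\qquad\text{on }\partial U .
\]
This completes (A1), and gives $\phi\ge0$ outside $U$.

Third, at distance at least $4\eta_*$ from $U$, every $\overline H_j$ is
$o(\hat b)$. Indeed $d_j-\eta_j\ge2t+3\eta_*$ if $\cD_j$ is not buried, and
$d_j-\eta_j\ge3t-\eta$ if it is. Hence $\phi\le2\hat b$ there. Lemma \ref{dead}
with $c=0$ and the maximum principle now prove (1).

We next separate the fields of the different domains. Let $H_j$ be the bounded
solution of
\[
 \Delta H_j=k^2H_j\ \text{ in }\R^2\setminus\cO_j,\qquad
 H_j=\phi\ \text{ on }\partial\cO_j .
\]
By Lemma \ref{barrier}, $\frac12\underline H_j\le\phi\le2\overline H_j$ on
$\partial\cO_j$. The same bounds hold for $H_j$ by the maximum principle, so
\begin{equation}\label{Hj}
 |k^{-1}\log H_j+d_j|\le2\eta\qquad\text{on }\overline\cB\setminus\cO_j .
\end{equation}
By Lemma \ref{direction} with radius $t/2$, we can choose $\eta$ so that, for
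each end $j$ of $e$,
\begin{equation}\label{grad}
 \nabla H_j=kH_j\big(-\nabla d_j+O(\beta^2)\big)
 \qquad\text{in }B(\bar y_e,2\beta).
\end{equation}
Put $R=\phi-P-\sum H_j$. By \eqref{tail}, $|\Delta R-k^2R|\le k^2\hat b$ in
$\cB\setminus\bigcup\cO_j$, and the left side vanishes in $U$. On
$\partial\cO_j$ we have $R=-P-\sum_{l\ne j}H_l$, with $d_l\ge7t/4$ and
$|x-\bar y_e|\ge3t/4$. On $\partial\cB$ we have $d\ge1$. The maximum principle
gives
\begin{equation}\label{R}
 |R|\le e^{-k(7t/4-3\kappa)}\qquad\text{in }\cB\setminus\textstyle\bigcup\cO_j .
\end{equation}
Interior estimates on balls of radius $1/k$ give the same bounds for the
gradients of $R$, $H_j$ and $P_e$, up to a factor $Ck$, wherever they are used
below.

In particular, the gradient of $(\phi-P_e)/\hat q_e$ near $y_e$ is bounded by a
constant $C(k)$. Hence $\|h_e\|_\infty\le C(k)\eps$, and (A2) holds for the new
cores when $\eps$ is small.

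\subsection{Balance of forces}\label{sec:balance}

Let $I_j$ be the set of cores of $\cS_j$. For an arbitrary pair $(\zeta,\psi)$,
define $H_j$ as above from the values of $\psi/a$ on $\partial\cO_j$. Set
\[
 \Lambda=e^{-k(2t-\kappa)},\qquad
 s_e=\frac{\hat q_eH_j(y_e)}{\Lambda},\qquad
 W_j=\sum_{i\in I_j}\w(y_i,F_i),\qquad
 \widehat W=\frac{(W_j)_j}{a^2k\Lambda},
\]
where, in $s_e$, the index $j$ is the first end of $e$. Let $\Pi$ be the
orthogonal projection onto $\ker A$, and let $A^\dagger$ be the Moore--Penrose
inverse of $A$. The map $E$ consists of the maps of the $\cS_j$ together with
\[
 E_e^1=\frac{F_e\cdot n_e}{q_e},\qquad
 E_e^2=-\frac{F_e\cdot n_e^\perp}{q_e},\qquad
 E_e^3=\sgn(\sigma_e)\big[\Pi(s-\sigma)-A^\dagger\widehat W\big]_e .
\]

\smallskip\noindent\textbf{Proof of (A4).}
If $E=0$, then $F_e=0$ for all $e$. Also $A^\dagger\widehat W=0$, since this
vector is orthogonal to $\ker A$. So $W=(W_j)\in\bigoplus\mathcal W_j$ is
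orthogonal to the range of $A$. By (F1), $|W|\le C|\sum W_j|$. Condition (A4)
for each $\cS_j$ gives the conclusion.

\smallskip
It remains to prove (A3) for the new parameters. Let $\zeta=\mathcal
M(\zeta,\psi_\zeta)$.

\smallskip\noindent\textbf{The positions.}
Let $e$ have ends $(j,l)$. By \eqref{Hj}, both $H_j(y_e)$ and $H_l(y_e)$ lie
between $e^{-k(t+\kappa/4)}$ and $e^{-k(t-\kappa/4)}$. The field $P_e$ exerts
no force on its own core, because $\nabla G_k$ is odd. Near $y_e$, the other
$H_{j'}$, the other $P_{e'}$ and $R$ are exponentially smaller than $H_j$ and
$H_l$, by \eqref{Hj}, \eqref{Pe} and \eqref{R}. Since $\eps\le k^{-2}$,
\eqref{grad} gives
\[
 \frac{F_e}{akq_e}=-H_j\nabla d_j-H_l\nabla d_l+O(\beta^2)(H_j+H_l)
 \qquad\text{at }y_e .
\]
Put $\alpha_j=\Delta d_j(\bar y_e)$ and $\alpha_l=\Delta d_l(\bar y_e)$. In the
frame $(n_e,n_e^\perp)$, Taylor's formula gives at $y_e$, up to errors
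$O(\beta^2)$,
\[
 -\nabla d_j=(1,-\alpha_j\beta p_e^2),\qquad
 -\nabla d_l=(-1,-\alpha_l\beta p_e^2),\qquad
 d_l-d_j=2\beta p_e^1 .
\]
Suppose that $p_e^1=\pm1$. By \eqref{Hj} and $\eta\le\beta^2$, one of $H_j$ and
$H_l$ is exponentially larger than the other, and $\pm E_e^1>0$. This
contradicts \eqref{face}. Hence $|p_e^1|<1$ and $E_e^1=0$, which gives
\begin{equation}\label{equal}
 H_l(y_e)=\big(1+O(\beta^2)\big)H_j(y_e).
\end{equation}
It follows that
\[
 E_e^2=akH_j(y_e)\big[(\alpha_j+\alpha_l)\beta p_e^2+O(\beta^2)\big].
\]
For small $\beta$, \eqref{nondeg} and \eqref{face} exclude $p_e^2=\pm1$.

\smallskip\noindent\textbf{The charges.}
We compute the flux of $\mathsf S_k(\phi,\phi)$ out of $\{d_j<t/2\}$ in two
ways. In this set the field $(\hat g(x,\phi)-k^2\phi)\nabla\phi$ is locally a
gradient, and it vanishes near the boundary. By \eqref{stress}, \eqref{zerow}
and \eqref{adaptw}, the flux equals $-W_j/a^2$.

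Now insert $\phi=H_j+P+\sum_{l\neq j}H_l+R$. On $\{d_j=t/2\}$, up to powers of
$k$, these four terms and their gradients are bounded respectively by
\[
 e^{-k(t/2-2\eta)},\qquad e^{-k(3t/2-2\kappa)},\qquad
 e^{-k(3t/2-2\eta)},\qquad e^{-k(7t/4-3\kappa)} .
\]
So every term of the flux is $o(\Lambda)$, except possibly those of $\mathsf
S_k(H_j,H_j)$ and $2\mathsf S_k(H_j,P)$. For these two, apply \eqref{stress} in
$\{d_j>t/2\}$, where $H_j$ and $P$ decay exponentially at infinity. The first
flux vanishes, and the second gives
\[
 -\frac{W_j}{a^2}=\sum_e\hat q_e\int\rho_e^{y_e,\eps}\,\w(x,\nabla H_j)\,dx
 +o(\Lambda).
\]
If $j$ is not an end of $e$, then $d_j(\bar y_e)\ge t+20\kappa$, and the
corresponding term is $o(\Lambda)$. For the other terms we use \eqref{grad} and
\eqref{equal}. This yields
\[
 \widehat W=-As+O(\beta)|s|+o(1).
\]
We have $A^\dagger A=\mathrm{Id}-\Pi$, $\Pi\sigma=\sigma$ and $\sgn
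s_e=\sgn\sigma_e$. Therefore
\begin{equation}\label{E3}
 E_e^3=|s_e|-|\sigma_e|+O(\beta)|s|+o(1).
\end{equation}
By the bounds on $H_j(y_e)$,
\begin{equation}\label{se}
 |s_e|\ge e^{k\kappa/4}\ \text{ if }p_e^3=1,\qquad
 |s_e|\le e^{-k\kappa/4}\ \text{ if }p_e^3=-1 .
\end{equation}
Choose $e$ with $|s_e|$ maximal, and suppose that $|s_e|\ge3\max|\sigma_{e'}|$.
Then $E_e^3>0$ by \eqref{E3}, so $p_e^3=-1$ by \eqref{face}, which contradicts
\eqref{se}. Hence $|s|=O(1)$, and no $p_e^3$ equals $1$. If some $p_e^3$ were
equal to $-1$, then \eqref{E3}, \eqref{se} and (F2) would give $E_e^3<0$ for
small $\beta$, again contradicting \eqref{face}. This proves (A3), so $\cS$ is
admissible.

\subsection{Regularity estimates}

We finally prove (3), with $k$ and $\eps$ fixed. We claim that the steady
states of $\cS$ are bounded in each $C^i$, uniformly as $a\to0$.

In a fixed neighbourhood of $U_j$, the local nonlinearities do not depend on
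$a$, and the argument of Proposition \ref{exist} applies. In $\{d_j<t/2\}\setminus
U_j$ we have $\psi>0$ and $\Delta\psi=\tilde\tau_j(\psi)$. The functions
$\tilde\tau_j$ satisfy the hypotheses of Lemma \ref{flat} with constants
independent of $a$, which bounds $\psi$ on the rest of $\{d_j\le t/3\}$. In
$\{d>t/4\}$, the function $\phi$ solves an equation independent of $a$, with
bounds independent of $a$. The argument of Proposition \ref{exist} then bounds
$\phi$ in $C^i(\{d\ge t/3\})$. This proves the claim.

Take $a\to0$ and any corresponding sequence of steady states. Along a
subsequence $\zeta$ converges. By \eqref{close} and the claim, the steady
states converge in $C^m$ to $\sum\psi^j_{\zeta^j}$. The conditions
$\rho_i=\rho[h_i]$ and $F_i=0$ pass to the limit, so each $\psi^j_{\zeta^j}$ is
a steady state of $\cS_j$. Their supports are disjoint. Hence
$\limsup_{a\to0}\|\cS\|_i\le\max_j\|\cS_j\|_i$ for $i\le m$. This completes the
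proof of Proposition \ref{glue}. \qed

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Smooth flows with prescribed support}

\begin{proof}[Proof of Theorem \ref{main}]
Exhaust $D$ by smooth domains $D_1\Subset D_2\Subset\cdots$, none of whose
boundary curves is a circle. For each $n$, fix the framework given by Lemma
\ref{sleeve} for the pair $(D_n,D_{n+1})$. Let $\eta^{(n)}$ be its tolerance in
Proposition \ref{glue}, reduced so that $D_n^{+\eta^{(n)}}\Subset D$. All these
choices are made before any flow is constructed.

We build admissible schemes $\cS^{(n)}$ realizing $D_n$ within $\eta^{(n)}$.
Lemma \ref{lattice} gives $\cS^{(1)}$. Suppose that $\cS^{(n)}$ is known, and
put $\eta_*=\min(\eta^{(n)},\eta^{(n+1)}/6)$. Realize the other domains of the
$n$-th framework within $\eta_*$ by Lemma \ref{lattice}, and rescale their
schemes so that their norms $\|\cdot\|_n$ are at most $1$. Since $D_n$ is
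buried, Proposition \ref{glue} gives a scheme $\cS^{(n+1)}$ with body
$\overline{D_{n+1}}$ that realizes $D_{n+1}$ within $\eta^{(n+1)}$. We apply it
with $m=n$ and
\[
 \epsilon=\epsilon_n:=2^{-n}\min\{1,\delta(\cS^{(1)}),\dots,\delta(\cS^{(n)})\}.
\]
Then $\|\cS^{(n+1)}\|_i\le\max(\|\cS^{(n)}\|_i,1)+2^{-n}$ for $n\ge i$. So
$\sup_n\|\cS^{(n)}\|_i<\infty$ for every $i$.

Let $\psi_n$ be a steady state of $\cS^{(n)}$. A subsequence converges in every
$C^i(\R^2)$ to a solution $\psi$ of \eqref{steady}. Each $\psi_n$ has compact
support in $D$, which gives (1).

By a diagonal argument, we may assume that for each $n$ the variables belonging
to $\cS^{(n)}$ converge, to some $\zeta^{(n)}$. By Proposition \ref{glue}(2),
for $n\ge2$,
\[
 \|\psi-\psi_{\zeta^{(n)}}\|_{1,\overline{D_n}}\le\sum_{n'\ge n}\epsilon_{n'}
 \le\delta(\cS^{(n)}).
\]
So $\psi$ satisfies (A1) and (A2) for $\cS^{(n)}$, and in particular $\psi>0$ on
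$\partial D_n$. Moreover, it solves the equation of $\cS^{(n)}$ in $D_n$, with
adapted cores on which the forces vanish. Therefore, near every point of $D$,
\[
 \Delta\psi=\mathcal G(\psi),\qquad \Delta u=\mathcal G'(\psi)\,u ,
\]
for some smooth function $\mathcal G$. By Carleman's theorem \cite{Car}, a
solution of $\Delta v=Vv$ with bounded $V$ that vanishes to infinite order at a
point vanishes near that point. The set of flat points of $u$ is therefore open
and closed in $D$. It is not all of $D$, since $\psi$ is positive somewhere and
vanishes on $\partial D$. So it is empty. The local potentials $\mathcal
G'(\psi)$ then agree on overlaps and define $V$. This proves (2).

For (3), let $n\ge2$, and use Sard's theorem to choose a regular value $c$ of
$\psi$ with $0<c<\min_{\partial D_n}\psi$. The component $\Sigma$ of
$D_n\cup\{\psi>c\}$ that contains $D_n$ is relatively compact in $D$. Its
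boundary is a union of components of the compact regular curve $\{\psi=c\}$.
\end{proof}

\subsection{Stationary vortex patches}

We use two known results. The first is the stability of regular free boundaries
in the obstacle problem \cite{Caf,KN,PSU}. Let $v_n\ge0$ solve $\Delta
v_n=\mathbf 1_{\{v_n>0\}}$ in an open set and converge uniformly to $v_0$.
Assume that $\{v_0>0\}$ has there a smooth compact boundary $\Gamma$, and lies
on one side of it. Then, near $\Gamma$ and for large $n$, the set $\{v_n>0\}$
is bounded by an analytic normal graph over $\Gamma$, which tends to zero in
every $C^m$. The second is the Morse--Sard theorem for real functions in
$W^{2,r}_{\rm loc}(\R^2)$, $r>2$ \cite{DeP}: their critical values form a null
set.

\begin{proof}[Proof of Theorem \ref{patch}]
After a small perturbation, we may assume that $\partial D$ is analytic. The
Cauchy--Kovalevskaya theorem gives a function $v_0$ in an inner collar of
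$\partial D$, with $\Delta v_0=1$ and $v_0=|\nabla v_0|=0$ on $\partial D$.
Extend it by zero outside $D$. Fix $c>0$ so small that $\{0<v_0\le2c\}$ is a
collar without critical points, and put
\[
 \cD=D\setminus\{v_0\le c\},\qquad K=D\setminus\{v_0<c/2\}.
\]
For small $\eta$, let $\cS$ realize $\cD$ within $\eta$ (Lemma \ref{lattice}).
Let $U$ be its body and $\tau$ its tail law.

\smallskip\noindent\textbf{The outer patch.}
For small $\mu>0$, replace $\tau$ by a nondecreasing function that is smooth on
$(0,\infty)$ and equals $0$ on $(-\infty,0]$, $\mu$ on $(0,\mu c]$, and $\tau$
on $[\mu(c+\eta),\infty)$. This is possible because $\tau(s)/s\to\infty$ as
$s\to0$. Call the new law $g^\mu$. Let $\mathcal X$ be the weak-$*$ compact set
of functions $\xi$ supported in $K$ with $\|\xi\|_\infty\le\delta$. For
$(\zeta,\xi)\in\cZ\times\mathcal X$, solve
\[
 \Delta\psi=g^\mu(x,\psi)-\sum_iq_i\rho_i^{y_i,\eps_i}+\xi\ \text{ in }\cB,
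 \qquad\psi=0\ \text{ on }\partial\cB .
\]
The jump of the law at $s=0$ is filled in, as in the obstacle problem. The
properties of \eqref{mono} are unchanged. As $\mu,\delta\to0$ we have
$\psi\to\psi_\zeta$ in $C^1$, uniformly in $(\zeta,\xi)$. So we may assume that
$\psi$ is within the margin of $\cS$.

Let $v=\psi/\mu$, and suppose first that $\xi=0$. As in \eqref{bc}, for small
$\mu$ we have $v\ge c$ on $\partial U$ and $v\le c+\eta$ on
$\partial\cD^{+\eta}$. For a constant $C$ independent of $\eta$, the function
$v_0-C\eta$ is at most $c$ outside $U$, and is therefore a subsolution there.
The function $v_0+C\eta$ is a positive supersolution outside $\cD^{+\eta}$.
Hence
\[
 v\ge v_0-C\eta\ \text{ outside }U,\qquad
 v\le v_0+C\eta\ \text{ outside }\cD^{+\eta}.
\]
By \eqref{contr}, these bounds hold with $2C$ for all $\xi\in\mathcal X$, once
$\mu$ is fixed and $\delta$ is small.

Thus $v>0$ on $K\setminus U$, while $0\le v<c$ and $\Delta v=\mathbf
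1_{\{v>0\}}$ outside $K$. Comparison with $|x-x_0|^2/4$ shows that $v$ vanishes
at distance $C\sqrt\eta$ or more from $D$. By the stability result above, for
small $\eta$ the domain $D'=K\cup\{v>0\}$ has an analytic boundary that is
$\epsilon$-close to $\partial D$ in $C^m$. Also $\nabla v\neq0$ in $D'$ near
$\partial D'$, because $\Delta v=1$ there and $v=|\nabla v|=0$ on $\partial
D'$.

\smallskip\noindent\textbf{The inner interfaces.}
Put $\varpi=g^\mu(x,\psi)$. Near $K$ this is locally a smooth function of
$\psi$, and it equals $\mu$ near $\partial K$. The functions $\varpi|_K$ and
$\rho[h_i]$ belong to $W^{2,r}$, and they depend continuously on $(\zeta,\xi)$
in $C^1$.

Fix $\delta'>0$. For each $(\zeta,\xi)$, the Morse--Sard theorem provides a
step function $Q$ with
\[
 |Q(s)-s|\le\delta',\qquad Q(0)=0,\qquad Q(\mu)=\mu,
\]
whose jumps form a discrete set of regular values of $\varpi|_K$ and of all the
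$\rho[h_i]$, different from $0$ and $\mu$. The same $Q$ works in a
neighbourhood of $(\zeta,\xi)$. Combine finitely many of these functions by a
partition of unity on $\cZ\times\mathcal X$. We obtain a step function
$Q=Q_{\zeta,\xi}$ with the same properties, for which
\[
 \Xi(\zeta,\xi)=\mathbf 1_K\,\big(Q(\varpi)-\varpi\big)
 -\sum_iq_i\big(Q(\rho[h_i])-\rho[h_i]\big)^{y_i,\eps_i}
\]
depends continuously on $(\zeta,\xi)$ in $L^1$. For small $\delta'$ it belongs
to $\mathcal X$. So the map $(\zeta,\xi)\mapsto(\mathcal
M(\zeta,\psi),\Xi(\zeta,\xi))$ has a fixed point. There $E=0$ by (A3), the
cores are adapted, and
\[
 \Delta\psi=Q(\varpi)-\sum_iq_i\,Q(\rho_i)^{y_i,\eps_i}.
\]
The field $Q(\varpi)\nabla\psi$ is locally a gradient, and so is
$Q(\rho_i)\nabla\Phi_i$. Hence \eqref{cons}, \eqref{zerow}, \eqref{adapt} and
\eqref{adaptw} give
\[
 \sum_i\tilde m_i\,\w(\tilde y_i,F_i)=0,
\]
where $\tilde m_i$ and $\tilde y_i$ are the mass and the centroid of
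$Q(\rho_i)^{y_i,\eps_i}$. They differ from $1$ and $y_i$ by at most $C\delta'$.
So (A4) gives $\max|F_i|\le C\delta'\max|F_i|$, and all $F_i$ vanish when
$\delta'$ is small.

Each $\rho_i$ is now a smooth function of $\psi$. Consequently every jump of
$\Delta\psi$ in $D'$ lies on a compact regular level curve of $\psi$. There are
finitely many such curves. They are of class $C^{1,\nu}$, and two of them are
disjoint or equal. The function $\psi/\mu$ has all the required properties.
\end{proof}

\appendix

\section{Technical results}\label{app}

\begin{proof}[Proof of Lemma \ref{core}]
Let $\rho_0\ge0$ be smooth, radial and nonincreasing, of mass one, supported in
$\overline B_1$ and constant near $0$. The potential $\Theta=N*\rho_0$ is
strictly decreasing in $r=|z|$ and vanishes at $r=1$. Hence $\rho_0=f(\Theta)$
for a smooth bounded $f\ge0$ that vanishes on $(-\infty,0]$. We apply the
implicit function theorem at $(\Phi,\lambda_0,\lambda,h)=(\Theta,0,0,0)$ to
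\[
 \Phi=N*f(\Phi)+M\,(h+\lambda_0+\lambda\cdot z),\qquad
 \Phi(0)=\Theta(0),\qquad\int zf(\Phi)\,dz=0 .
\]
The linearization in $(\Phi,\lambda_0,\lambda)$ is a compact perturbation of
the identity, so it suffices to show that it is injective. An element of its
kernel satisfies
\[
 \varphi=N*(f'(\Theta)\varphi)+\lambda_0+\lambda\cdot z,\qquad
 \varphi(0)=0,\qquad\int zf'(\Theta)\varphi\,dz=0 .
\]
The first equation extends $\varphi$ to a solution of
$\Delta\varphi+f'(\Theta)\varphi=0$ in $\R^2$. We expand it in angular modes.

The radial mode is regular and vanishes at the origin. So it is zero, and
$\lambda_0=0$.

The first mode is regular, hence of the form $c\cdot\nabla\Theta$. The last
condition reads $\int z\,(c\cdot\nabla\rho_0)=-c=0$. So this mode vanishes, and
$\lambda=0$.

For a mode $\varphi_m(r)$ with $m\ge2$, put $\theta=-\Theta'>0$ and
$v=\varphi_m/\theta$. Then $v\to0$ at $0$ and at infinity, and
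$(r\theta^2v')'=(m^2-1)\theta^2v/r$. The maximum principle gives $v=0$.

The remaining assertions hold because $\Phi$ is uniformly close to $\Theta$.
\end{proof}

\begin{lem}[Dead cores]\label{dead}
There is $L>0$ such that the following holds with $\mathcal V(r)=e^{2-L/r}$.
Let $0<r_0\le L/k$ and $c\ge0$. Let $v\in W^{2,2}(B(x_0,r_0))$ satisfy $\Delta
v\ge\tau_{k,b}(v)$ on $\{v>c\}$, and $v\le b\mathcal V(kr_0)$ on the boundary.
Then $v(x_0)\le c$. For $r_0=L/k$, it suffices that $v\le2b$ on the boundary.
\end{lem}

\begin{proof}
For $r\le L$ we have
\[
 \mathcal V''+\mathcal V'/r\le L^2r^{-4}\mathcal V
 =L^{-2}\mathcal V(2-\log\mathcal V)^4\le T(\mathcal V),
\]
if $L$ is large. Put $\bar v=b\mathcal V(k|x-x_0|)$. On the set $\{v>c+\bar
v\}$ we have $\Delta v\ge\tau_{k,b}(\bar v)\ge\Delta\bar v$. By the maximum
principle this set is empty. Finally $\bar v(x_0)=0$ and $\mathcal V(L)=e>2$.
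\end{proof}

\begin{lem}[Smoothness up to the edge of the support]\label{flat}
Let $\ell(s)=1+|\log s|$. Let $\tau$ be nondecreasing on $[0,s_0]$, with
$\tau(0)=0$ and
\[
 |\tau^{(m)}(s)|\le C_ms^{1-m}\ell(s)^4\qquad(0<s\le s_0,\ m\ge0).
\]
If $0\le v\le s_0$ solves $\Delta v=\tau(v)$ in $B_{2r_0}$, then $v$ is smooth
in $B_{r_0}$. Its derivatives there are bounded in terms of $r_0$, $s_0$ and
the $C_m$.
\end{lem}

\begin{proof}
Let $x\in B_{r_0}$ with $s=v(x)>0$. Considering separately the sets $\{v\le
s\}$ and $\{v>s\}$, we find
\[
 0\le\Delta(v+s)\le C\ell(s)^4(v+s).
\]
Harnack's inequality gives $v\le Cs$ on a ball about $x$ of radius comparable
to $\ell(s)^{-2}$. By the gradient estimate, $s/2\le v\le2s$ on a smaller ball
of comparable radius. Rescale this ball to unit size and divide $v$ by $s$. All
derivatives of the resulting nonlinearity are bounded, so Schauder estimates
give
\[
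 |\nabla^mv(x)|\le C_m'\,s\,\ell(s)^{2m}.
\]
Thus all derivatives of $v$ on $\{v>0\}$ are bounded and tend to zero at
$\{v=0\}$. It follows that $v$ is smooth.
\end{proof}

\begin{lem}[Direction of the gradient]\label{direction}
Let $d$ be the distance to a closed set, and let $r_0>0$. Let $Y$ be a compact
subset of $\{d>r_0\}$ whose points each have a unique nearest point in that
set. For every $\delta>0$ there are $\eta>0$ and $k_0$ with the following
property. If $k\ge k_0$, $y\in Y$, and $H>0$ satisfies $\Delta H=k^2H$ and
$|k^{-1}\log H+d|\le2\eta$ on $\overline B(y,r_0)$, then
\[
 |\nabla H(y)+kH(y)\nabla d(y)|\le\delta kH(y).
\]
\end{lem}

\begin{proof}
Separation of variables gives, with the modified Bessel functions $I_0$ and
$I_1$,
\[
 \frac{\nabla H(y)}{kH(y)}=\frac{I_0(kr_0)}{I_1(kr_0)}\,
 \frac{\int_{\mathbb S^1}H(y+r_0\theta)\,\theta\,d\theta}
      {\int_{\mathbb S^1}H(y+r_0\theta)\,d\theta},
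\]
and $I_0/I_1\to1$ at infinity. We have $d(y+r_0\theta)\ge d(y)-r_0$, with
equality only for $\theta=-\nabla d(y)$. By compactness there is $c>0$ such
that $d(y+r_0\theta)\ge d(y)-r_0+c$ whenever $|\theta+\nabla d(y)|\ge\delta/2$.
Take $\eta=c/10$. The integral of $H$ over these directions is at most
$Ce^{-kc/2}$ times its integral over the arc $|\theta+\nabla d(y)|\le
c/(10r_0)$. The claim follows for large $k$.
\end{proof}

\end{document}
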